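\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Effective Elements of the Bloch Group]
{Effective Elements of the Bloch Group and Related Scissors Congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In the early 1980s, Sah and Dupont showed that every hyperbolic polyhedron is, up to stable scissors congruence, a signed sum of ideal tetrahedra. The Bloch invariant of a hyperbolic $3$-manifold is also such a sum. We ask when the negative terms can be removed. We prove that for algebraic elements of the pre-Bloch group the volume is the only obstruction: every such element of positive volume is a sum of positively oriented ideal tetrahedra. In particular, this holds for the Bloch invariant of every closed hyperbolic $3$-manifold. We then determine all elements of the Bloch group of $\mathbb{C}$ that are sums of this kind, which turns the rigidity conjecture into a positivity statement. As an application, we show that a regular hyperbolic tetrahedron with edge length $\ell$ is stably scissors congruent to a union of ideal tetrahedra if and only if $e^{\ell}$ is algebraic.
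\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec-intro}

The dilogarithm has been tied to volumes in hyperbolic $3$-space $\mathbb{H}^3$ since the work of Lobachevsky. The basic example is the ideal tetrahedron with vertices $\infty,0,1,z$, whose signed volume is the Bloch--Wigner function
\begin{align}\label{D-defn}
D(z):=\im \mathrm{Li}_2(z)+\log|z|\arg(1-z).
\end{align}
The tetrahedron is \emph{positively oriented} if $\im z>0$, and this is equivalent to $D(z)>0$.

The relations among ideal tetrahedra are recorded in the \emph{pre-Bloch group} $\PP(\CC)$ (see \cite{DS,NY,Zagier}). This abelian group is generated by symbols $[z]$ with $z\in\CC\setminus\{0,1\}$, subject to
\begin{align}
[u]+[v]&=\Big[\frac{u}{1-v}\Big]+\Big[\frac{v}{1-u}\Big]-\Big[\frac{uv}{(1-u)(1-v)}\Big], \label{Abel}\\
[z]&=-[1-z]=-[1/z], \label{symmetry}
\end{align}
with the convention $[0]=[1]=0$. Here \eqref{Abel} is Abel's form of the five-term relation. The function $D$ induces a homomorphism $\PP(\CC)\to\RR$, called the \emph{volume}. The \emph{Bloch group} $\BB(\CC)$ is the kernel of
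\begin{align}\label{wedge}
\PP(\CC)\longrightarrow \textstyle\bigwedge^2\CC^\times,\qquad [z]\longmapsto z\wedge(1-z).
\end{align}
We call $\xi\in\PP(\CC)$ \emph{algebraic} if it is an integral combination of symbols $[z]$ with $z\in\overline{\QQ}$. We call it \emph{effective} if, for some $n\geq0$,
\begin{align}\label{effective}
\xi=[z_1]+\cdots+[z_n],\qquad \im z_1,\dots,\im z_n>0.
\end{align}

Hyperbolic manifolds are the main source of such elements. Neumann and Yang \cite{NY} attached to each oriented complete hyperbolic $3$-manifold $M$ of finite volume its \emph{Bloch invariant} $\beta(M)\in\BB(\CC)$. It is algebraic and satisfies $D(\beta(M))=\operatorname{vol}(M)$. It can be computed from an ideal triangulation, in which flat and negatively oriented tetrahedra are allowed. Whether these can be avoided is the geometric triangulation problem, which grew out of Thurston's notes \cite{Thurston}.

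For cusped manifolds, Epstein and Penner \cite{EP} gave a decomposition into convex ideal polyhedra, and Luo, Schleimer and Tillmann \cite{LST} found geometric triangulations of finite covers. In a recent preprint, Ge \cite{Ge} constructed geometric ideal triangulations of the cusped manifolds themselves, and he noted in \cite[Section 6.2]{Ge} that their Bloch invariants therefore have the form \eqref{effective}. Thurston's deformation theory carries this conclusion over to sufficiently long Dehn fillings. For a general closed manifold, we know of no earlier proof that $\beta(M)$ is effective. Effective elements also occur outside topology. For example, Fang's work \cite{Fang} on Nahm's conjecture in rank two rests on finding solutions of Nahm's equations that give effective elements of $\BB(\CC)$.

The same issue arises for polyhedra. Let $\mathcal{S}$ be the scissors congruence group of $\mathbb{H}^3$. It is generated by finite unions of geodesic tetrahedra, with ideal vertices allowed, modulo dissection and isometry. Two polyhedra with the same class in $\mathcal{S}$ are called \emph{stably scissors congruent}. Sending $[z]$ to the signed class of the corresponding ideal tetrahedron defines a homomorphism $\PP(\CC)\to\mathcal{S}$. Sah \cite{Sah} and Dupont and Sah \cite{DS} proved that it is surjective (see also \cite[Proposition 2.3]{Neumann}). Their theorem represents a polyhedron as a \emph{difference} of two unions of ideal tetrahedra.

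These results lead to one question: which elements of $\PP(\CC)$ are effective? For $\xi=\beta(M)$ this is the Bloch group form of the geometric triangulation problem; we have not seen it posed in print for general $\xi$. A nonzero effective element clearly has positive volume. Our main result says that for algebraic elements nothing more is required.

\begin{theorem}\label{thm-main}
Let $K\subset\CC$ be a number field that contains $\ii$ and is stable under complex conjugation. Let $\xi\in\PP(\CC)$ be an integral combination of symbols $[z]$ with $z\in K$. If $D(\xi)>0$, then $\xi$ has the form \eqref{effective} with $z_1,\dots,z_n\in K$. In particular, a nonzero algebraic element of $\PP(\CC)$ is effective if and only if its volume is positive.
\end{theorem}

We stress that the conclusion concerns $\xi$ itself and not a multiple of it, and that the volume may be arbitrarily small. For example, $\sum_{w^n=\ii}[w]$ lies in $\BB(\CC)$ and has volume $D(\ii)/n$, so it is effective for every $n\geq1$. Taking $\xi=\beta(M)$, we obtain the following consequence at once.

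\begin{corollary}\label{cor-closed}
The Bloch invariant of every closed oriented hyperbolic $3$-manifold is a sum of positively oriented ideal tetrahedra.
\end{corollary}

This is a statement about the Bloch invariant only. We do not claim that these tetrahedra triangulate the manifold.

Transcendental elements meet a second obstruction. Combining it with Theorem \ref{thm-main}, we answer the question completely for the Bloch group. Recall that the \emph{rigidity conjecture} (see \cite{Neumann}) asserts that all elements of $\BB(\CC)$ are algebraic.

\begin{theorem}\label{thm-B}
A nonzero element of $\BB(\CC)$ is effective if and only if it is algebraic and has positive volume. Hence the rigidity conjecture holds if and only if every element of $\BB(\CC)$ of positive volume is effective.
\end{theorem}

We also decide whether the differences in the theorem of Sah and Dupont are needed. The answer depends on the arithmetic of the polyhedron.

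\begin{theorem}\label{thm-poly}
Say that a polyhedron in $\mathbb{H}^3$ is of \emph{ideal type} if it is stably scissors congruent to a finite disjoint union of ideal tetrahedra.
\begin{enumerate}
\item Every polyhedron whose vertices have algebraic coordinates in the Klein model is of ideal type.
\item A compact regular tetrahedron with edge length $\ell$ is of ideal type if and only if $e^\ell$ is algebraic.
\item A compact tetrahedron with edge lengths $\ell_1,\dots,\ell_6$ is not of ideal type if $e^{\ell_1},\dots,e^{\ell_6}$ are algebraically independent.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{thm-main} has two halves. We first show that an element of positive volume differs from an effective one by a signed sum of symbols $[x]$ for which $\sum|x|^{3/4}$ is as small as we please. This rests on a group-valued version of Bloch's theorem \cite{Bloch} that the five-term relation characterizes $D$. Its proof uses the doubling limit of Hyers \cite{Hyers}, the link between the linearized five-term relation and entropy (see Cathelineau \cite{Cathelineau}), and an argument in the spirit of Erd\H{o}s's characterization of the logarithm \cite{Erdos}. We then construct one element of small volume that absorbs every such error exactly. The tools here are telescoping sums of five-term relations. The simplest of them underlies the evaluation of $\sum_{n\geq2}L(1/n^2)$ by Richmond and Szekeres \cite{RS}, where $L$ is the Rogers dilogarithm.

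The paper is arranged as follows. Section \ref{sec-pre} contains the telescoping inequalities. Section \ref{sec-approx} treats the approximation. In Section \ref{sec-absorb} we construct the absorbing element and prove Theorem \ref{thm-main}. Theorems \ref{thm-B} and \ref{thm-poly} are proved in Section \ref{sec-app}.

\section{Preliminaries}\label{sec-pre}

In Sections \ref{sec-pre}--\ref{sec-absorb} we fix a field $K$ as in Theorem \ref{thm-main}. It is dense in $\CC$ and has no real embedding. Let $\PP_K$ be the subgroup of $\PP(\CC)$ generated by the $[z]$ with $z\in K$. For $\xi,\xi'\in\PP_K$ we write $\xi\geq\xi'$ if $\xi-\xi'$ has the form \eqref{effective} with all $z_j\in K$. This relation is transitive, inequalities can be added, and common terms can be cancelled.

\subsection{Some forms of the five-term relation}
For $t\in K$ and $a\in K^\times$ we define
\begin{align}\label{E-defn}
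E(t;a):=[1+t/a].
\end{align}
By \eqref{symmetry} we have $E(t;a)=[-a/t]$ for $t\neq0$. Setting $(u,v)=(-a/t,-b/t)$ in \eqref{Abel}, we obtain, whenever $t(t+a)(t+b)\neq0$,
\begin{align}\label{E-rel}
E(t;a)+E(t;b)=E(t+b;a)+E(t+a;b)+E\big(t(t+a+b);ab\big).
\end{align}
The last term equals $[(1+t/a)(1+t/b)]$. Let $Q$ be the open first quadrant of $\CC$. Then
\begin{align}\label{E-pos}
E\big(t(t+a+b);ab\big)\geq0\qquad\text{if } t/a,\ t/b\in Q.
\end{align}
In the variables $u=1+t/a$ and $v=1+t/b$, the relation \eqref{E-rel} reads
\begin{align}\label{star-rel}
[u]+[v]=[u\star v]+[v\star u]+[uv],\qquad u\star v:=1+(u-1)\frac{v}{v-1}.
\end{align}
The case $u=v=z$ is the duplication formula
\begin{align}\label{dup}
2[z]=2[z+1]+[z^2],\qquad\text{or equivalently}\qquad [z^2]=2[z]+2[-z].
\end{align}
In particular,
\begin{align}\label{shift}
2[z]\geq2[z+n]\qquad (z\in K\cap Q,\ n\in\ZZ_{\geq0}).
\end{align}

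Finally, put $z^*:=1-\bar z$. The automorphism $\xi\mapsto\xi^*:=-\bar\xi$ of $\PP_K$ sends $[z]$ to $[z^*]$. It preserves both the relation $\geq$ and the volume.

\subsection{Two telescoping inequalities}
One may picture $E(t;a)$ as the edge from $t$ to $t+a$. The next two lemmas move small collections of edges.

\begin{lemma}\label{lem-pair}
Let $t,a,b\in K^\times$ and $t'=t+a+b$. If $t/a,\,t/b,\,t'/a,\,t'/b\in Q$, then
\begin{align}\label{pair}
2E(t;a)+2E(t;b)\geq 2E(t';a)+2E(t';b)+2E(tt';ab),
\end{align}
and each term on the right is $\geq0$.
\end{lemma}

\begin{proof}
Since $E(t+b;a)=[t'/a]$, it follows from \eqref{shift} that $2E(t+b;a)\geq2E(t';a)$. The same holds with $a$ and $b$ interchanged. Now multiply \eqref{E-rel} by $2$. The last assertion follows from \eqref{E-defn} and \eqref{E-pos}.
\end{proof}

\begin{lemma}\label{lem-transport}
Let $e_1,\dots,e_d\in K^\times$ and $f_k:=e_1+\cdots+e_k$. Let $T\in K$ and $n_1,\dots,n_d\in\ZZ_{\geq0}$. Suppose that $t/e_j\in Q$ for all $j$ and all $t\in\CC$ with
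\begin{align*}
|t-T|\leq(2+n_1+\cdots+n_d)(|e_1|+\cdots+|e_d|).
\end{align*}
Then
\begin{align}\label{transport}
d^{\,d}\sum_{j=1}^d2E(T;e_j)\geq 2E(T+n_1f_1+\cdots+n_df_d;e_1).
\end{align}
\end{lemma}

The important feature is that the left side does not depend on the $n_k$.

\begin{proof}
Put $f_0=0$ and
\begin{align*}
B(t):=\sum_{j=1}^d2E(t;e_j),\qquad P_k(t):=\sum_{j=1}^k2E(t+f_{j-1};e_j).
\end{align*}
Every edge used below starts in the disc of the hypothesis. Hence it is $\geq0$ and may be discarded, and \eqref{E-pos} applies at its starting point.

We have $B(t)\geq2E(t+e_i;e_j)$, by \eqref{E-rel} if $i\neq j$ and by \eqref{shift} if $i=j$. Summing over $j$ gives $dB(t)\geq B(t+e_i)$. Therefore $d^{\,j-1}B(T)\geq B(T+f_{j-1})$, and so
\begin{align}\label{BP}
d^{\,d}B(T)\geq P_d(T).
\end{align}

Next, apply \eqref{E-rel} at the point $t_{ij}=t+f_{i-1}+f_{j-1}$ with $(a,b)=(e_i,e_j)$, and sum over $1\leq i,j\leq k$. For fixed $i$ we have the telescoping sum
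\begin{align*}
\sum_{j=1}^k\big(E(t_{ij};e_i)-E(t_{ij}+e_j;e_i)\big)=E(t+f_{i-1};e_i)-E(t+f_k+f_{i-1};e_i),
\end{align*}
and similarly for fixed $j$. Thus
\begin{align*}
P_k(t)-P_k(t+f_k)=\sum_{i,j=1}^kE\big(t_{ij}(t_{ij}+e_i+e_j);e_ie_j\big)\geq0.
\end{align*}
Using this $n_k$ times and then discarding the last edge, for $k=d,d-1,\dots$, we get
\begin{align*}
P_d(T)\geq P_d(T+n_df_d)\geq P_{d-1}(T+n_df_d)\geq\cdots\geq P_1(T+n_df_d+\cdots+n_1f_1).
\end{align*}
Together with \eqref{BP}, this proves \eqref{transport}.
\end{proof}

\section{Approximation by effective elements}\label{sec-approx}

For $\xi\in\PP_K$ we define
\begin{align}\label{nu-defn}
\nu(\xi):=\inf\Big\{\sum_j|x_j|^{3/4}\ :\ \xi=\sum_j\pm[x_j],\ x_j\in K\Big\},
\end{align}
where the sums are finite and repetitions are allowed. Clearly $\nu(-\xi)=\nu(\xi)$ and $\nu(\xi+\xi')\leq\nu(\xi)+\nu(\xi')$. The goal of this section is the following result.

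\begin{theorem}\label{thm-approx}
Let $\xi\in\PP_K$ with $D(\xi)>0$, and let $\eta>0$. There exist $n\geq1$ and $x\in K$ with $\im x>0$ such that $\nu(\xi-n[x])<\eta$.
\end{theorem}

Let $G$ be the Hausdorff completion of $\PP_K$ with respect to $\nu$. It is a complete metric abelian group. In an equation in $\PP_K$ or $G$, the symbol $O(r)$ denotes an element with $\nu\leq Cr$ for some constant $C$.

\subsection{Auxiliary results}

\begin{lemma}\label{lem-holder}
For $x,x'\in K$ with $|x|,|x'|\leq1/100$ we have
\begin{align}\label{holder}
[x']-[x]=O\big(|x'-x|^{2/3}\big).
\end{align}
\end{lemma}

\begin{proof}
Put $W(u,v):=[u/(1-v)]-[u]$ and $v\circ w:=1-(1-v)(1-w)$. From \eqref{Abel} and the definition we have
\begin{align}
W(u,v)+W(v,u)&=\Big[\frac{uv}{(1-u)(1-v)}\Big], \label{W1}\\
W(u,v\circ w)&=W(u,v)+W\Big(\frac{u}{1-v},w\Big). \label{W2}
\end{align}
For $|u|,|v|\leq1/2$, the definition gives $W(u,v)=O(|u|^{3/4})$. By \eqref{W1} it follows that
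\begin{align}\label{W-trivial}
W(u,v)=O\big(\min(|u|,|v|)^{3/4}\big).
\end{align}

Suppose that $|u|,|u'|,|v|\leq1/10$. Write $u'=u\circ s$ with $s=(u'-u)/(1-u)$. By \eqref{W2} and \eqref{W-trivial} we have $W(v,u')-W(v,u)=O(|s|^{3/4})$. Hence \eqref{W1} gives
\begin{align}\label{W-perturb}
W(u',v)=W(u,v)+O\big((|u'-u|+|uv|)^{3/4}\big).
\end{align}
Now let $|u|,|v|\leq1/50$. Taking $w=v$ in \eqref{W2} and $u'=u/(1-v)$ in \eqref{W-perturb}, we get $W(u,v\circ v)=2W(u,v)+O(|uv|^{3/4})$. By \eqref{W1}, the same formula holds for $W(u\circ u,v)$. Therefore
\begin{align}\label{W-move}
W(u\circ u,v)=W(u,v\circ v)+O\big(|uv|^{3/4}\big).
\end{align}

Let $0<|u|,|v|\leq1/100$, and choose $m\geq0$ with $1/200<2^m|v|\leq1/100$. For $0\leq j\leq m$ put
\begin{align*}
u_j:=1-(1-u_0)^{2^j},\qquad v_j:=1-(1-v)^{2^j}.
\end{align*}
Here $u_0\in K$ is taken so close to $1-(1-u)^{2^{-m}}$ that $|u_m-u|\leq|uv|$ and $|u_j|\leq2^{j-m+1}|u|$ for all $j$. We also have $|v_j|\leq2^{j+1}|v|$. Using \eqref{W-perturb} once and \eqref{W-move} $m$ times, we find that
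\begin{align*}
W(u,v)=W(u_0,v_m)+O\big((m+1)|uv|^{3/4}\big).
\end{align*}
Since $|u_0|\leq400|uv|$ and $2^m\leq|uv|^{-1}$, this and \eqref{W-trivial} give $W(u,v)=O(|uv|^{2/3})$.

If $0<|x'-x|\leq|x'|/100$, then \eqref{holder} follows on taking $(u,v)=(x,1-x/x')$. If $|x'-x|>|x'|/100$, then $|x|,|x'|\leq101|x'-x|$, and \eqref{holder} follows from \eqref{nu-defn}.
\end{proof}

For a function $A$ with values in $G$ we write
\begin{align*}
\partial A(a,b):=A(a)+A(b)-A(a+b).
\end{align*}

\begin{lemma}\label{lem-additive}
Let $A:\CC\to G$ be continuous and odd, with $A(2s)=2A(s)$ and $A(s)=O(|s|^{1/2})$ near $0$. Suppose that $s\mapsto\partial A(as,bs)$ is additive for all $a,b\in\CC$. Then $A$ is additive.
\end{lemma}

\begin{proof}
(1) Let $m\geq2$ be an integer. The function
\begin{align*}
\Phi(s):=A(ms)-mA(s)=-\sum_{j=1}^{m-1}\partial A(js,s)
\end{align*}
is additive. For $N=m^k$ we therefore have
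\begin{align}\label{Phi-power}
A(Ns)-NA(s)=\sum_{j=0}^{k-1}m^{k-1-j}\Phi(m^js)=\Phi(km^{k-1}s).
\end{align}
By the binary expansion of $N$, the element $NA(s)$ is a sum of terms $A(2^js)$ with distinct $j$ and $2^j\leq N$. Hence the left side of \eqref{Phi-power} is $O(|Ns|^{1/2})$ for small $|Ns|$, uniformly in $N$. Fix $p\in\CC$, take $s=p/(km^{k-1})$ and let $k\to\infty$. Then $Ns\to0$, so $\Phi(p)=0$. Thus $A(ms)=mA(s)$ for all $m\in\ZZ$. By continuity, $A$ is additive on every real line through $0$.

(2) Let $\zeta=e^{\ii\phi}$ be a root of unity of order $N\geq3$. Put $c_j=\cos j\phi$ and $\Psi(s):=\partial A(\zeta s,\bar\zeta s)$. Since $\Psi$ is additive and $\sum_{j\bmod N}c_j\zeta^j=N/2$, we deduce from (1) that
\begin{align*}
\Psi(Ns/2)=\sum_{j\bmod N}\Psi(c_j\zeta^js)=\sum_{j\bmod N}A\big((c_{j-1}+c_{j+1}-2c_1c_j)\zeta^js\big)=0.
\end{align*}
By continuity, $\partial A(a,b)=0$ whenever $|a|=|b|$.

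(3) Let $a,b$ be linearly independent over $\RR$. Placing the circumcentre of a triangle with sides $a,b,a+b$ at the origin, we can write $a=p_1-p_2$ and $b=p_2-p_3$ with $|p_1|=|p_2|=|p_3|$. By (2) we have $A(p_i-p_j)=A(p_i)-A(p_j)$, and hence $\partial A(a,b)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-approx}}
We need the following form of Hyers's limit. Let $\psi$ be a continuous $G$-valued function near $0\in\CC$ with $2\psi(s)-\psi(2s)=O(|s|^{4/3})$. Consecutive terms of the sequence $2^n\psi(2^{-n}s)$ differ by $O(2^{-n/3}|s|^{4/3})$. Hence
\begin{align}\label{Hyers}
\psi^\infty(s):=\lim_{n\to\infty}2^n\psi(2^{-n}s)
\end{align}
exists and is continuous on $\CC$. It satisfies $\psi^\infty(2s)=2\psi^\infty(s)$, and $\psi^\infty(s)=\psi(s)+O(|s|^{4/3})$ near $0$.

\begin{proof}[Proof of Theorem \ref{thm-approx}]
(1) Setting $(u,v)=(x,h/(x+h))$ in \eqref{Abel}, we obtain
\begin{align}\label{increment}
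[x+h]-[x]=\Big[\frac{h}{1-x}\Big]+\Big[\frac{h}{x+h}\Big]-\Big[\frac{h}{(1-x)(x+h)}\Big].
\end{align}
By \eqref{increment} and Lemma \ref{lem-holder}, the map $x\mapsto[x]$ extends from $K$ to a continuous function $F:\CC\setminus\{1\}\to G$ with $F(0)=0$. The relations \eqref{dup}, \eqref{holder} and \eqref{increment} extend to $F$. Consequently, for small $h$ and uniformly for $x$ in compact subsets of $\CC\setminus\{0,1\}$,
\begin{align}\label{F-increment}
F(x+h)-F(x)=\partial F\Big(\frac{h}{1-x},\frac hx\Big)+O\big(|h|^{4/3}\big).
\end{align}

Fix $a,b\in\CC$ with $ab(a+b)\neq0$, and put $x=a/(a+b)$ and $c=ab/(a+b)$. Apply \eqref{F-increment} to the three increments between the points $x$, $x+cs$ and $x+c(s+t)$. Using \eqref{holder} again, we obtain for small $s,t$ that
\begin{align}\label{almost-additive}
\partial F\big(a(s+t),b(s+t)\big)=\partial F(as,bs)+\partial F(at,bt)+O\big((|s|+|t|)^{4/3}\big).
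\end{align}

(2) By \eqref{almost-additive} with $a=b=1$, the limit \eqref{Hyers} exists for $\psi(s)=2F(s)-F(2s)$ and is additive. Put $\Gamma(s):=\psi^\infty(s/(2\log2))$. Then $\Gamma:\CC\to G$ is additive and continuous, and $\Gamma(s)=O(|s|^{2/3})$ near $0$. The function
\begin{align*}
\widetilde F(s):=F(s)+\Gamma(s\log|s|)
\end{align*}
satisfies $2\widetilde F(s)-\widetilde F(2s)=\psi(s)-\psi^\infty(s)=O(|s|^{4/3})$. We may therefore form $A:=\widetilde F^\infty$.

We check the hypotheses of Lemma \ref{lem-additive}. Clearly $A(s)=O(|s|^{1/2})$ near $0$. By \eqref{dup} we have $2\widetilde F(s)+2\widetilde F(-s)=F(s^2)=O(|s|^{4/3})$, so $A$ is odd. If $ab(a+b)=0$, then $\partial A(as,bs)=0$. Otherwise
\begin{align*}
\partial\widetilde F(as,bs)=\partial F(as,bs)+\Gamma\big(s(a\log|a|+b\log|b|-(a+b)\log|a+b|)\big).
\end{align*}
Hence $\widetilde F$ also satisfies \eqref{almost-additive}, and in the limit $\partial A(as,bs)$ is additive in $s$. It follows that $A$ is additive.

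(3) Substituting $F(s)=A(s)-\Gamma(s\log|s|)+O(|s|^{4/3})$ into \eqref{F-increment}, we get
\begin{align}\label{F-derivative}
F(x+h)-F(x)=\Gamma\big(g(x)h\big)+O\big(|h|^{4/3}\big),\qquad g(x):=-\frac{\log|x|}{1-x}-\frac{\log|1-x|}{x}.
\end{align}
Let $\omega$ be a smooth path from $x_0$ to $x_1$ in $\CC\setminus\{0,1\}$. Cut it into $N$ pieces of equal length and sum \eqref{F-derivative}. The total error is $O(N^{-1/3})$, and so
\begin{align}\label{F-integral}
F(x_1)-F(x_0)=\Gamma\Big(\int_\omega g(x)\,dx\Big).
\end{align}
If $\omega$ is the positively oriented boundary of a disc $\Delta$ in the upper half-plane, then Green's formula gives
\begin{align*}
\int_\omega g(x)\,dx=2\ii\iint_\Delta\frac{\partial g}{\partial\bar x}=2\iint_\Delta\frac{\im x}{|x(1-x)|^2},
\end{align*}
with respect to area measure. These integrals take all small positive values. Hence $\Gamma$ vanishes on $\RR$, and $\Gamma(s)=\gamma(\im s)$ for an additive map $\gamma:\RR\to G$.

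By \eqref{D-defn} we have $\im(g(x)\,dx)=dD(x)$. Thus \eqref{F-integral} shows that $F-\gamma\circ D$ is constant, and letting $x\to0$ shows that the constant is $0$. The image of $\xi$ in $G$ is therefore $\gamma(D(\xi))$. Since $D$ takes all small positive values on the upper half-plane, we can write $D(\xi)=nD(y)$ with $n\geq1$ and $\im y>0$. Then $\xi=nF(y)$ in $G$, and it suffices to take $x\in K$ close to $y$.
\end{proof}

\section{Absorption of small elements}\label{sec-absorb}

We now show that the error in Theorem \ref{thm-approx} can be removed at an arbitrarily small cost in volume. This is where we use that $K$ is a number field.

\begin{theorem}\label{thm-absorb}
For every $V>0$ there exist $\rho\in\PP_K$ and $\eta>0$ such that $D(\rho)<V$ and
\begin{align*}
\rho+\xi\geq0\qquad\text{for all $\xi\in\PP_K$ with $\nu(\xi)<\eta$.}
\end{align*}
\end{theorem}

\subsection{Auxiliary results}
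Let $r=[K:\QQ]$ and let $\OO_K$ be the ring of integers. For $z\in K$ put $\|z\|:=\max_\sigma|\sigma z|$, where $\sigma$ runs over the embeddings of $K$. This extends to the maximum norm on $K\otimes\RR\cong\CC^{r/2}$. The symbols $|z|$, $\arg z$ and $\im z$ always refer to the given embedding. We measure arguments in degrees.

We make three choices. First, choose a $\QQ$-basis $g_1,\dots,g_r$ of $K$ with $|g_i-1|<1/100$, and put $L:=\sum_i\ZZ g_i$.

Second, choose $c_1=0,c_2,\dots,c_d\in K$ with $|c_j|<1/100$ such that the lattice
\begin{align*}
\Lambda:=\ZZ e_1+\cdots+\ZZ e_d,\qquad e_j:=(1+c_j)(1-c_j),
\end{align*}
contains $\OO_K$ and all the $g_i^{-1}L$. This is possible because the elements $1-c^2$ with $|c|<1/100$ generate the additive group of $K$. Indeed, they generate $1$ and $4cc'=(c+c')^2-(c-c')^2$ for small $c,c'$, and any $x\in K$ equals $N^2\cdot4cc'$ with $c=x/(4N)$ and $c'=1/N$. Note that $e_1=1$. As before, put $f_k=e_1+\cdots+e_k$. These elements also generate $\Lambda$, so there is a constant $C_0$ such that
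\begin{align}\label{lattice-rep}
\text{every $h\in\Lambda$ equals $\textstyle\sum_km_kf_k$ for some integers $m_k$ with $|m_k|\leq C_0\|h\|$.}
\end{align}

Third, let $\kappa\geq1$ be a constant, large in terms of the previous choices, and define
\begin{align}
\Omega&:=\{z\in\Lambda:\ 0^\circ<\arg z\leq70^\circ,\ \|z\|\leq\kappa\im z\},\\
\Omega_k&:=\{z\in\Omega:\ 2^k\leq\im z<2^{k+1}\}.
\end{align}
The required size of $\kappa$ appears in the proofs of Lemmas \ref{lem-steer} and \ref{lem-shell}. For a finite multiset $Z$ of points of $\Omega$ we write
\begin{align*}
\langle Z\rangle:=\sum_{z\in Z}2[z],\qquad \mu(Z):=\sum_{z\in Z}(\im z)^{-7/8}.
\end{align*}

The first two lemmas bound an arbitrary small tetrahedron by tetrahedra with shapes in $\Omega$. Their constants do not depend on the height of $z$.

\begin{lemma}\label{lem-steer}
Let $z\in K$ with $5^\circ\leq\arg z\leq60^\circ$ and $|z|$ sufficiently large. There is a finite multiset $Z$ in $\Omega$ with $\langle Z\rangle\geq2[z]$ and $\mu(Z)=O(|z|^{-7/8})$.
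\end{lemma}

\begin{proof}
Put $M=|z|$. All constants in this proof are independent of $\kappa$. For each embedding $\sigma$, at most four Gaussian integers $u$ satisfy $|\sigma(z-u)|<1$. On the other hand, every circular sector of angle $8^\circ$ and of a suitable fixed radius $C_1$ contains more than $4r$ Gaussian integers. We can therefore choose $u\in\ZZ[\ii]$ such that $|z-u|\leq C_1$, $|\sigma(z-u)|\geq1$ for all $\sigma$, and
\begin{align*}
y:=\frac{u-1}{z-u}
\end{align*}
has argument between $40^\circ$ and $50^\circ$. Since $\|u-1\|=|u-1|$, we have
\begin{align}\label{y-size}
\frac{M}{2C_1}\leq|y|\leq\|y\|\leq2M.
\end{align}

Put $g=g_1+\cdots+g_r$ and choose an integer $N\geq1$ with $p:=Ngy\in L$. Let $p':=p+Ng$, so that
\begin{align}\label{ratio}
\frac{p'}{p}=1+\frac1y=\frac{z-1}{u-1}.
\end{align}
Let $2^m\leq N<2^{m+1}$. We use coordinates with respect to $g_1,\dots,g_r$. For $0\leq k\leq m$, round the coordinates of $p$ up to multiples of $2^k$ to get $p_k$, and round those of $p'$ down to multiples of $2^k$ to get $p_k'$. Coordinatewise,
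\begin{align*}
p=p_0\leq p_1\leq\cdots\leq p_m\leq p_m'\leq\cdots\leq p_1'\leq p_0'=p'.
\end{align*}
Changing one coordinate at a time, we refine this chain to a path $p=t_0,t_1,\dots,t_J=p'$. Each step has the form $t_j-t_{j-1}=2^kg_i$ with $0\leq k\leq m$ and $t_j\in2^kL$, and each $k$ occurs at most $2r$ times. Moreover, $\|t_j/N-gy\|=O(1)$.

For such a step put
\begin{align*}
v_j:=\frac{t_j}{t_j-t_{j-1}}=\frac{N}{2^k}\cdot\frac{t_j/N}{g_i}\in g_i^{-1}L\subset\Lambda.
\end{align*}
For large $M$, the argument of $v_j$ lies between $35^\circ$ and $55^\circ$. By \eqref{y-size}, both $|v_j|$ and $\|v_j\|$ lie between positive constant multiples of $MN/2^k$. Hence, if $\kappa$ is large, the multiset $Z=\{u,v_1,\dots,v_J\}$ lies in $\Omega$. Summing a geometric series gives $\mu(Z)=O(M^{-7/8})$.

Finally, put $u_j:=1+(u-1)t_j/t_0$. Then $u_0=u$, and $u_J=z$ by \eqref{ratio}. Since $v_j/(v_j-1)=t_j/t_{j-1}$, we have $u_j=u_{j-1}\star v_j$. Also $u_j=z(1+O(1/M))$ and $v_j\star u_{j-1}=v_j(1+O(1/M))$, uniformly in $j$. Thus $v_j\star u_{j-1}$ and $u_{j-1}v_j$ lie in the upper half-plane, and \eqref{star-rel} gives $[u_{j-1}]+[v_j]\geq[u_j]$. Summing over $j$ and doubling, we obtain $\langle Z\rangle\geq2[z]$.
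\end{proof}

\begin{lemma}\label{lem-reduce}
Let $z\in K$ with $\im z>0$ and $|z|$ sufficiently large. There is a finite multiset $Z$ in $\Omega$ with
\begin{align}\label{reduce}
\langle Z\rangle+\langle Z\rangle^*\geq2[z],\qquad \mu(Z)=O(|z|^{-3/4}).
\end{align}
\end{lemma}

\begin{proof}
(1) We first extend Lemma \ref{lem-steer} to the range $0^\circ<\arg z<5^\circ$. Put $b=1-\ii$, $n=\lfloor|z|/10\rfloor$ and
\begin{align*}
t_j:=z-1-(n-j)(1+b),\qquad 0\leq j\leq n.
\end{align*}
Then $t_0/|z|=z/|z|-(2-\ii)/10+O(1/|z|)$. For large $|z|$ this gives $7^\circ<\arg t_0<14^\circ$, and hence $0^\circ<\arg t_j<14^\circ$ for all $j$. Applying Lemma \ref{lem-pair} $n$ times with $a=1$, we get
\begin{align*}
2[1+t_0]+2[1+t_0/b]\geq2E(t_n;1)=2[z].
\end{align*}
Both points on the left have modulus at least $|z|/2$ and argument between $5^\circ$ and $60^\circ$. So the conclusion of Lemma \ref{lem-steer} holds whenever $0^\circ<\arg z\leq60^\circ$.

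(2) The element $\langle Z\rangle+\langle Z\rangle^*$ is invariant under $*$. Replacing $z$ by $z^*$ if necessary, we may assume that $\re z\geq1/2$. Let $n\geq0$ be the least integer with $\arg(z+n)\leq60^\circ$. Then $n\leq|z|+1$, and \eqref{dup} gives
\begin{align*}
2[z]=2[z+n]+\sum_{j=0}^{n-1}[w_j]^*,\qquad w_j:=\big((z+j)^2\big)^*.
\end{align*}
For $j<n$ the argument of $(z+j)^2$ lies strictly between $120^\circ$ and $180^\circ$. Hence $0^\circ<\arg w_j<60^\circ$ and $|w_j|\geq|z|^2$. Apply (1) to $z+n$ and to each $w_j$, and let $Z$ be the union of the resulting multisets. Then the inequality in \eqref{reduce} holds, and
\begin{align*}
\mu(Z)=O\big(|z|^{-7/8}+|z|\cdot|z|^{-7/4}\big)=O(|z|^{-3/4}).
\end{align*}
This proves the lemma.
\end{proof}

The next lemma is the key step. It says that boundedly many tetrahedra with shapes of size $\sqrt Y$ bound \emph{any} $\sqrt Y$ tetrahedra with shapes in $\Omega$ of size $Y$.

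\begin{lemma}\label{lem-shell}
There is a constant $C_2$ with the following property. For each sufficiently large $k$ there is a multiset $S_k$ of at most $C_2$ points $s\in\Omega$, all with
\begin{align}\label{source-size}
2^{k/2-2}\leq\im s<2^{k/2+1},
\end{align}
such that $\langle S_k\rangle\geq\langle Z\rangle$ for every multiset $Z$ of at most $2^{k/2}$ points of $\Omega_k$.
\end{lemma}

\begin{proof}
Put $Y=2^k$. Let $\varepsilon>0$ be small in terms of $\kappa$ and the earlier choices, and let $Y$ be large in terms of $\varepsilon$.

For $z\in\Omega_k$ put $z^\circ=z-m$, where $m\geq0$ is the largest integer with $\arg(z-m)\leq70^\circ$. By \eqref{shift} we have $2[z^\circ]\geq2[z]$. Moreover,
\begin{align*}
z^\circ\in\Lambda,\qquad \|z^\circ\|\leq4\kappa Y,\qquad Y\leq\im z^\circ<2Y,\qquad \arg z^\circ=70^\circ+O(1/Y).
\end{align*}
Divide the set of all these points $z^\circ$ into cells of diameter at most $\varepsilon^2Y$ for the norm $\|\cdot\|$. The number of cells can be bounded independently of $k$. It is enough to construct a suitable multiset for each cell and take the union.

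Fix a cell and a point $w$ in it. Put
\begin{align*}
n:=\lfloor\varepsilon Y\rfloor,\qquad w':=w-1-n(f_1+\cdots+f_d),
\end{align*}
so that $\|w'\|\leq5\kappa Y$. Since $K\otimes\RR\cong\CC^{r/2}$, the element $w'$ has a square root in $K\otimes\RR$ whose component at the given embedding lies in $Q$. Fix an integer $N_0\geq1$ with $N_0/(1\pm c_j)\in\OO_K$ for all $j$, and choose $t\in N_0\OO_K$ within bounded distance of this square root. Let $S$ be the multiset of the $2d$ points
\begin{align*}
1+\frac{t}{1\pm c_j}\in\OO_K,\qquad 1\leq j\leq d.
\end{align*}
Their arguments lie between $30^\circ$ and $40^\circ$, and their moduli lie between $0.9\sqrt Y$ and $1.6\sqrt Y$. Hence they satisfy \eqref{source-size}. Their norms $\|\cdot\|$ are at most $C_3\sqrt{\kappa Y}$, where $C_3$ depends only on the $c_j$. So $S$ lies in $\Omega$ provided that $\kappa\geq16C_3^2$.

For integers $0\leq l\leq\varepsilon^3\sqrt Y$ put $T_l:=(t+2l)(t+2l+2)\in\OO_K$. Apply Lemma \ref{lem-pair} at the point $t+2l$ with $(a,b)=(1+c_j,1-c_j)$. Its hypothesis holds because all four quotients have argument close to $35^\circ$. Summing over $j$ and $l$, we get
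\begin{align}\label{emit}
\langle S\rangle\geq\sum_l\sum_{j=1}^d2E(T_l;e_j).
\end{align}

We have $\|T_l-w'\|=O\big((l+1)\sqrt{\kappa Y}\big)$, which is at most $\varepsilon^2Y$. Let $z^\circ$ be any point of the cell. Then $h:=(z^\circ-w)+(w'-T_l)$ lies in $\Lambda$, and $C_0\|h\|\leq2C_0\varepsilon^2Y\leq n$. By \eqref{lattice-rep} we can write
\begin{align*}
z^\circ-1=T_l+n(f_1+\cdots+f_d)+h=T_l+n_1f_1+\cdots+n_df_d
\end{align*}
with integers $0\leq n_i\leq2n$. The disc in Lemma \ref{lem-transport} for $T=T_l$ lies within distance $O(\varepsilon Y)$ of $w$, and $|e_j-1|<10^{-4}$. So that lemma applies, and since $e_1=1$ it gives
\begin{align}\label{deliver}
d^{\,d}\sum_{j=1}^d2E(T_l;e_j)\geq2[z^\circ].
\end{align}
This holds for every $l$ and every $z^\circ$ in the cell, and there are at least $\varepsilon^3\sqrt Y$ values of $l$. By \eqref{emit} and \eqref{deliver}, the union of $d^{\,d}\lceil\varepsilon^{-3}\rceil$ copies of $S$ has the required property for this cell.
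\end{proof}

\begin{lemma}\label{lem-supply}
For every $V>0$ there exist $\rho_0\in\PP_K$ and $\eta_0>0$ such that $D(\rho_0)<V$ and $\rho_0\geq\langle Z\rangle$ for every finite multiset $Z$ in $\Omega$ with $\mu(Z)<\eta_0$.
\end{lemma}

\begin{proof}
For large $l$, let $R_l$ be the union of $\lceil4\cdot2^{3l/8}\rceil$ copies of $S_l$. By Lemma \ref{lem-shell},
\begin{align}\label{R-bound}
\langle R_l\rangle\geq\langle Z'\rangle\quad\text{for every multiset $Z'$ of at most $2\cdot2^{7l/8}$ points of $\Omega_l$.}
\end{align}
By \eqref{source-size}, $R_l$ can meet $\Omega_k$ only if $2k-2<l<2k+6$. Hence the $R_l$ together have $O(2^{3k/4})$ points in $\Omega_k$. Choose $k_0\geq2$ so large that $R_k$ is defined and this number is at most $2^{7k/8}$ for all $k\geq k_0$. Put
\begin{align*}
\rho_0:=\sum_{l=k_0}^{2k_0+6}\langle R_l\rangle,\qquad \eta_0:=2^{-k_0}.
\end{align*}
Since $D(s)=O(|s|^{-1}\log|s|)$ as $s\to\infty$, we have $D(\langle R_l\rangle)=O(l\,2^{-l/8})$. So $D(\rho_0)<V$ if $k_0$ is large enough.

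Suppose that $\mu(Z)<\eta_0$. Then $Z$ lies in $\Omega_{k_0}\cup\cdots\cup\Omega_{k_1}$ for some $k_1\geq k_0$, and it has at most $2^{7k/8}$ points in each $\Omega_k$. Let $R$ be the union of $R_{k_0},\dots,R_{k_1}$. For $k_0\leq k\leq k_1$, the inequality \eqref{R-bound} gives
\begin{align*}
\langle R_k\rangle\geq\langle Z\cap\Omega_k\rangle+\langle R\cap\Omega_k\rangle.
\end{align*}
Sum over $k$ and cancel the common terms. Since $R$ does not meet $\Omega_k$ for $k>k_1$, we get $\langle R'\rangle\geq\langle Z\rangle$, where $R'$ consists of the points of $R$ with imaginary part less than $2^{k_0}$. These points come from multisets $R_l$ with $l<2k_0+6$. Hence $\rho_0\geq\langle R'\rangle\geq\langle Z\rangle$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm-absorb} and \ref{thm-main}}

\begin{proof}[Proof of Theorem \ref{thm-absorb}]
Take $\rho_0$ and $\eta_0$ from Lemma \ref{lem-supply} with $V/2$ in place of $V$, and put $\rho:=\rho_0+\rho_0^*$. Then $D(\rho)<V$.

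Let $\eta$ be small and suppose that $\xi=\sum_j\pm[x_j]$ with $x_j\in K^\times$ and $\sum_j|x_j|^{3/4}<\eta$. If $x_j$ is real, then \eqref{Abel} with $(u,v)=(x_j,\ii x_j)$ expresses $[x_j]$ through four symbols whose arguments are nonreal and of modulus at most $2|x_j|$. At the cost of replacing $\eta$ by $8\eta$, we may thus assume that no $x_j$ is real.

One of the numbers $1/x_j$ and $1-1/x_j$ lies in the upper half-plane; call it $z_j$. By \eqref{symmetry} we have $[x_j]=\pm[z_j]$, so $\xi+\sum_j2[z_j]\geq0$. All the $|z_j|$ are large because $\eta$ is small. Apply Lemma \ref{lem-reduce} to each $z_j$ and let $Z$ be the union of the resulting multisets. Then
\begin{align*}
\xi+\langle Z\rangle+\langle Z\rangle^*\geq0,\qquad\mu(Z)=O(\eta).
\end{align*}
If $\eta$ is small enough, then $\mu(Z)<\eta_0$. Hence $\rho\geq\langle Z\rangle+\langle Z\rangle^*$, and $\rho+\xi\geq0$.
\end{proof}

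\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $\rho$ and $\eta$ from Theorem \ref{thm-absorb} with $V=D(\xi)$. Since $D(\xi-\rho)>0$, Theorem \ref{thm-approx} gives
\begin{align*}
\xi-\rho=n[x]+\xi',\qquad n\geq1,\quad x\in K,\quad\im x>0,\quad\nu(\xi')<\eta.
\end{align*}
Therefore $\xi=n[x]+(\rho+\xi')\geq0$. The last assertion follows because any finite set of algebraic numbers lies in a field $K$ of the required kind.
\end{proof}

\section{Applications to the Bloch group and to polyhedra}\label{sec-app}

Let $\delta:\CC\to\CC$ be a derivation. The alternating form
\begin{align*}
q_\delta(z\wedge w):=\im\Big(\frac{\delta z}{z}\cdot\overline{\Big(\frac{\delta w}{w}\Big)}\Big)
\end{align*}
defines a homomorphism $\bigwedge^2\CC^\times\to\RR$. A direct computation gives
\begin{align}\label{q-positive}
q_\delta\big(z\wedge(1-z)\big)=\frac{|\delta z|^2\,\im z}{|z(1-z)|^2}.
\end{align}
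The positivity of \eqref{q-positive} on the upper half-plane is an algebraic form of the concavity of the volume of an ideal tetrahedron as a function of its angles. The same positivity underlies the rigidity arguments of Neumann and Zagier \cite{NZ} and of Rivin \cite{Rivin}.

\subsection{Effective elements of the Bloch group}

\begin{proof}[Proof of Theorem \ref{thm-B}]
An algebraic element of positive volume is effective by Theorem \ref{thm-main}. Conversely, suppose that $\xi\in\BB(\CC)$ is nonzero and has the form \eqref{effective}. Then $D(\xi)>0$. Applying $q_\delta$ to $\sum_jz_j\wedge(1-z_j)=0$ and using \eqref{q-positive}, we see that $\delta z_j=0$ for all $j$ and all derivations $\delta$. For every transcendental number there is a derivation of $\CC$ that does not vanish on it. Hence all the $z_j$ are algebraic.

It follows that the rigidity conjecture implies the positivity statement. For the converse, note that $[\ii]\in\BB(\CC)$ and $D(\ii)>0$. Given $\xi\in\BB(\CC)$, the element $\xi+n[\ii]$ has positive volume for large $n$. If it is effective, then it is algebraic, and so is $\xi$.
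\end{proof}

\subsection{Polyhedra of ideal type}
Recall that the Dehn invariant is the homomorphism $\mathcal{S}\to\RR\otimes(\RR/\pi\ZZ)$ that sends a polyhedron to $\sum\ell\otimes\theta$. Here $\ell$ and $\theta$ are the length and the dihedral angle of an edge, and ideal vertices are truncated by horoballs. For the ideal tetrahedron of shape $z$ with $\im z>0$, it equals (see \cite{DS,Neumann})
\begin{align}\label{Dehn}
2\big(\log|1-z|\otimes\arg z-\log|z|\otimes\arg(1-z)\big),
\end{align}
with angles now in radians.

\begin{proof}[Proof of Theorem \ref{thm-poly}]
(1) Let $P$ have algebraic vertices. By the theorem of Sah and Dupont, there are ideal tetrahedra $T_j$, tetrahedra $U_k$ and isometries $g_k$ such that the indicator functions satisfy
\begin{align}\label{indicator}
1_P=\sum_j\pm1_{T_j}+\sum_k\pm\big(1_{U_k}-1_{g_kU_k}\big)
\end{align}
off the planes of the faces involved. Fix the number of terms and their signs. In the Klein model, \eqref{indicator} is then a first-order condition on the vertices of the $T_j$ and $U_k$ and on the matrix entries of the $g_k$, with real algebraic parameters. By the Tarski--Seidenberg transfer principle, it has a solution in real algebraic numbers. So the class of $P$ is the image of an algebraic element $\xi\in\PP(\CC)$. Since $D(\xi)=\operatorname{vol}(P)>0$, Theorem \ref{thm-main} shows that $P$ is of ideal type.

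(2) Let $\delta$ be a derivation of $\RR$, extended to $\CC$ by $\delta\ii=0$. For a length $\ell$ and an angle $\theta$ put
\begin{align*}
\dot\ell:=\frac{\delta(e^\ell)}{e^\ell},\qquad \dot\theta:=\frac{\delta(e^{\ii\theta})}{\ii e^{\ii\theta}}.
\end{align*}
These numbers are real, and $\ell\otimes\theta\mapsto\dot\ell\,\dot\theta$ is a homomorphism on $\RR\otimes(\RR/\pi\ZZ)$. It sends \eqref{Dehn} to $2q_\delta(z\wedge(1-z))$. By \eqref{q-positive}, every polyhedron of ideal type therefore satisfies
\begin{align}\label{obstruction}
\sum_{\text{edges}}\dot\ell\,\dot\theta\geq0\qquad\text{for all derivations $\delta$ of $\RR$.}
\end{align}

A regular tetrahedron has $\cos\theta=\cosh\ell/(2\cosh\ell+1)$. Applying $\delta$, we get
\begin{align}\label{regular}
-\dot\theta\sin\theta=\frac{\dot\ell\sinh\ell}{(2\cosh\ell+1)^2}.
\end{align}
If $e^\ell$ is transcendental, we can choose $\delta$ with $\dot\ell=1$. Then $\dot\theta<0$, which violates \eqref{obstruction}. If $e^\ell$ is algebraic, the vertices can be taken to be algebraic, and (1) applies.

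(3) The set of edge length vectors of compact tetrahedra is connected and open in $\RR^6$. Lengths and dihedral angles are smooth functions of each other, since the Gram matrices of the vertices and of the faces are mutually inverse up to diagonal scaling. Hence the Jacobian matrix $J=(\partial\theta_i/\partial\ell_j)$ is invertible everywhere. It is symmetric by Schl\"afli's formula, so its signature is constant. Along the family of regular tetrahedra, $\theta$ has negative derivative with respect to $\ell$, by the computation in \eqref{regular}. Thus at every tetrahedron there is a vector $v\in\RR^6$ with $v^{\mathrm T}Jv<0$.

If the $e^{\ell_j}$ are algebraically independent, we can choose $\delta$ with $\dot\ell_j=v_j$ for all $j$. Each $\cos\theta_i$ is obtained from the $e^{\ell_j}$ by rational operations over $\QQ$ and square roots of positive quantities. The chain rule therefore gives $\dot\theta_i=(Jv)_i$. So $\sum_i\dot\ell_i\dot\theta_i=v^{\mathrm T}Jv<0$, which again violates \eqref{obstruction}.
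\end{proof}

\end{document}
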